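\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{question}{Question}

\newcommand{\CS}{\mathfrak{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\epf}{\qquad$\diamond$\medskip}

\title{Strong property (T) for the Brin--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\ge 2$ and let $dV$ be Brin's $d$-dimensional version of R.~Thompson's group $V$. We prove that $dV$ has Lafforgue's strong Banach property (T). In particular $dV$ is a Kazhdan group, and each of its isometric actions on a Banach space of non-trivial type has a fixed point. The proof uses finite Heisenberg groups inside centralizers of involutions, which become exponentially distorted once a second coordinate is available. It also applies to twisted Brin--Thompson groups, so every finitely generated group embeds quasi-isometrically in a finitely generated simple group with strong Banach property (T). Together with a recent criterion, the theorem shows that $dV$ is not sofic.
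\end{abstract}

\section{Introduction}

R.~Thompson's group $V$ acts properly by isometries on a Hilbert space, by a theorem of Farley \cite{Farley}. In this paper we show that its higher-dimensional relatives $2V,3V,\ldots$ lie at the opposite extreme. They have Kazhdan's property (T), they fix a point whenever they act isometrically on a uniformly convex Banach space, and their rigidity persists for representations of small exponential growth.

We view $dV$ as a group of homeomorphisms of a product of $d$ Cantor sets, as in Brin's original paper \cite{Brin}. These groups are simple \cite{Brin,Baker}, finitely presented \cite{HM}, and of type $F_\infty$ \cite{FMWZ}. Belk and Zaremsky \cite{BZ} introduce twisted versions, in which the coordinates may also be permuted.

Our starting point is the work of Bleak, Bowman, Gordon, Graham, Hughes, Matucci and Sapir \cite{Cent}. They determine element centralizers in the Higman--Thompson groups. For an involution of $V$ without fixed points, the centralizer is $\mathrm{Maps}(\CS,\Z/2)\rtimes V$. They also prove that cyclic subgroups are undistorted, and suggest studying distortion in other families of Thompson groups. We bring these two themes together. The centralizers just mentioned contain large finite Heisenberg groups, and it is the distortion of these finite groups in $2V$ which produces rigidity.

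Weaker fixed point properties of $dV$ are known. Kato proves Serre's property FA in \cite{Kato}, and Balasubramanya, Fournier-Facio and Genevois exclude loxodromic elements in actions on hyperbolic spaces in \cite{NL}. Both properties are shared by $V$. Callard and Salo \cite{CS} find a distorted cyclic subgroup of $2V$. This rules out proper actions on CAT(0) cube complexes, and hence Farley's construction, but it does not rule out proper actions on Hilbert spaces. We have not seen an earlier proof of property (T) for $dV$, although we cannot exclude very recent independent work on that special case of our theorem.

Strong property (T) is introduced by Lafforgue in \cite{Laf1}. Its Banach form, for all spaces of non-trivial type, is proved for higher-rank simple groups over non-archimedean local fields and their cocompact lattices by Lafforgue \cite{Laf2} and Liao \cite{Liao}. De la Salle treats non-uniform lattices in \cite{dlS}, and L\'ecureux, de la Salle and Witzel prove strong property (T) for $\widetilde A_2$-lattices in \cite{LSW}. For real higher-rank lattices, fixed point theorems on uniformly convex spaces are due to Oppenheim \cite{Opp} and to de Laat and de la Salle \cite{LS}. All the infinite groups with strong property (T) that we know of come from algebraic groups or Euclidean buildings.

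Our proof borrows from this literature. The use of Bourgain's Fourier estimate \cite{Bourgain} to control averages over finite nilpotent groups goes back to \cite{Laf2}, and Heisenberg groups are central to \cite{Opp,LS}. Averaging over a commuting subgroup is in the spirit of Shalom's splitting theorem \cite{Shalom}. Our word length estimates are guided by the interpretation of elements of $2V$ as reversible Turing machines \cite{BB,CS}.

Section \ref{defs} is expository, and a reader who knows these groups needs only the notation of Subsection \ref{copies}. The main proof occupies Sections \ref{short}--\ref{global}, and the corollaries are derived in Section \ref{cors}.

\subsection{Statement of the results}

A Banach space $B$ has \emph{type $p$ with constant $T$} if
\[
\E\Big\|\sum_i\varepsilon_iv_i\Big\|^p\le T^p\sum_i\|v_i\|^p
\]
for every finite family of vectors $v_i$, where the $\varepsilon_i$ are independent uniform signs. It has \emph{non-trivial type} if this holds for some $p>1$ and some $T$. Every uniformly convex space has non-trivial type.

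Throughout the paper $G$ denotes either $dV$ with $d\ge2$, or a finitely generated twisted Brin--Thompson group with at least three coordinates. We write $|g|$ for word length in $G$.

\begin{theorem}\label{main}
For every $p\in(1,2]$ and $T\ge1$ there is $\sigma>0$ with the following property. For every $M\ge1$ there are finitely supported symmetric probability measures $m_j$ on $G$ and a constant $K$ such that, whenever $\pi$ is a representation of $G$ on a Banach space of type $p$ with constant $T$ satisfying
\begin{equation}\label{growth}
\|\pi(g)\|\le Me^{\sigma|g|}\qquad(g\in G),
\end{equation}
there is a projection $P$ onto the invariant vectors, commuting with $\pi(G)$, with
\[
\|\pi(m_j)-P\|\le K2^{-j}\qquad(j\ge1).
\]
That is, $G$ has strong Banach property (T).
\end{theorem}

The order of the quantifiers matters here. The rate $\sigma$ does not depend on $M$, and the measures do not depend on $\pi$.

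\begin{corollary}\label{fixed}
Every affine action of $G$ with uniformly bounded linear part on a Banach space of non-trivial type has a fixed point. In particular $G$ has property (T), and every isometric action of $G$ on an $L^q$-space with $1<q<\infty$ has a fixed point.
\end{corollary}

Farley's theorem shows that $d\ge2$ is needed. The hypothesis on type cannot be dropped either: an infinite group acts isometrically and without fixed points on the hyperplane $\sum f=1$ in its own $\ell^1$-space.

The twisted case shows that strong property (T) places no restriction on finitely generated subgroups.

\begin{corollary}\label{embed}
Every finitely generated group embeds quasi-isometrically in a finitely generated simple group with strong Banach property (T).
\end{corollary}

Chaudkhari, Juschenko and Muliarchyk have recently shown that Thompson's groups are sofic \cite{CJM}. Here too the second coordinate changes the answer. The next corollary, unlike the results above, depends on the non-soficity criterion of \cite{OAI}, which we state in Section \ref{cors} and use without reproving it.

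\begin{corollary}\label{sofic}
The group $G$ is not sofic. In particular $2V$ is not sofic.
\end{corollary}

Our argument concerns cohomology in degree one, and it uses the linearity of averaging in an essential way. We leave the following questions open.

\begin{question}
Does $H^i(dV;B)$ vanish for all $i\ge1$ and all isometric representations on spaces $B$ of non-trivial type, when $d\ge2$?
\end{question}

\begin{question}
Does every isometric action of $2V$ on a complete CAT(0) space have a fixed point?
\end{question}

\subsection{The approach in outline}

Cut the Cantor cube $\Omega$ into $2^k$ strips, and let an element $g$ act on all of the strips at once. In $V$ such a diagonal element has length exponential in $k$. In $G$ it has length $O(k)$, because the address of a strip can be stored on another coordinate while $g$ acts.

The strips carry $2^k$ commuting copies of $G$. If each copy moved every vector by a definite amount, one would expect the diagonal to move every vector by a power of $2^k$. Its length is too small for that. We make this precise with finite Heisenberg groups, and obtain a vector which is almost fixed by the short elements supported in one half of $\Omega$.

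Think of the other half as a hole. A translate of our vector depends, up to a small error, only on where the hole is sent. A second Heisenberg group shows that an average over many disjoint positions of the hole is almost fixed by all of $G$. The two steps together give an averaging operator which halves displacement, and we iterate it.

\section{Basic definitions}\label{defs}

All groups act on the left. We identify the letters $0,1$ with the elements of $\F$, and words of length $k$ with elements of $\F^k$. The standard bilinear form on $\F^k$ is written $a\cdot b$, and $\E$ denotes a uniform average over a finite set.

\subsection{Cantor cubes and bricks}

Let $\CS=\{0,1\}^{\mathbb N}$, let $I$ be a countable set containing $1$ and $2$, and put $\Omega=\CS^I$. A \emph{brick map} $\iota:\Omega\to\Omega$ prefixes each coordinate by a fixed finite word, all but finitely many of these words being empty. Its image is a \emph{brick}. Every clopen set is a finite disjoint union of bricks.

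For a word $a$ and $\omega\in\Omega$, we write $a\omega$ for the result of prefixing the \emph{first} coordinate of $\omega$ by $a$. Thus $\Omega=0\Omega\sqcup1\Omega$.

\subsection{Elements of the Brin--Thompson groups}

Let $\Gamma$ be a group of permutations of $I$. It acts on $\Omega$, with $\gamma$ moving the $i$th coordinate to position $\gamma(i)$. A homeomorphism $g:U\to U'$ of clopen sets is \emph{allowable} if there are finitely many brick maps $\iota_j,\iota'_j$ and elements $\gamma_j\in\Gamma$ such that the bricks $\iota_j(\Omega)$ partition $U$, the bricks $\iota'_j(\Omega)$ partition $U'$, and
\begin{equation}\label{table}
g\iota_j=\iota'_j\gamma_j\quad\text{for all }j.
\end{equation}
Allowable maps are closed under inverses, composition, and restriction to clopen sets. The allowable homeomorphisms of $\Omega$ form the \emph{twisted Brin--Thompson group} $G$. When $I=\{1,\ldots,d\}$ and $\Gamma$ is trivial, this is $dV$.

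Our standing assumption is that either $G=dV$ with $d\ge2$, or else $|I|\ge3$ and $\Gamma$ is finitely generated with finitely many orbits on $I$.

\begin{fact}[\cite{Brin,Baker,HM,BZ}]\label{simple}
The group $G$ is finitely generated and simple, and $\Gamma$ is quasi-isometrically embedded in $G$.
\end{fact}

Being simple, $G$ is generated by its involutions. We fix a generating set of involutions $s_1,\ldots,s_r$ and use it to measure length. Theorem \ref{main} does not depend on this choice.

\begin{lemma}\label{extend}
Any two non-empty clopen sets are related by an allowable homeomorphism. Every allowable homeomorphism between proper clopen subsets of $\Omega$ extends to an element of $G$.
\end{lemma}

\pf Partition both sets into bricks, and halve bricks until the two partitions have the same size. For the second statement, apply the first to the complements. \epf

We regard $V$ as the subgroup of $G$ acting by prefix replacements on the first coordinate alone. We fix $t\in V$ with
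\[
t(0\omega)=00\omega,\qquad t(10\omega)=01\omega,\qquad t(11\omega)=1\omega .
\]
For $i\ne i'$, the \emph{baker's map} $\beta_{i,i'}\in G$ moves the first letter of coordinate $i$ to the front of coordinate $i'$. We put $\beta=\beta_{1,2}$.

\subsection{Local copies and diagonal copies}\label{copies}

For a brick map $\iota$ and $g\in G$, let $g[\iota]\in G$ act as $\iota g\iota^{-1}$ on $\iota(\Omega)$ and as the identity elsewhere. If $\iota(\omega)=a\omega$ we write $g[a]$. Note that $(g[a])[c]=g[ca]$. For fixed $\iota$, the map $g\mapsto g[\iota]$ is an endomorphism of $G$, so it increases length by at most a constant factor.

The \emph{doubling endomorphism} is $D(g)=g[0]g[1]$. Its powers are the diagonal copies
\[
D^k(g)=\prod_{a\in\F^k}g[a],\qquad D^k(g)(a\omega)=a\,g(\omega).
\]
For $u\in\F^k$, the \emph{translation} $X_u\in V$ is given by $X_u(a\omega)=(a+u)\omega$ for $a\in\F^k$. It satisfies
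\begin{equation}\label{transl}
X_u\,g[a]\,X_u^{-1}=g[a+u].
\end{equation}

\section{Distortion of diagonal copies}\label{short}

This is the only section which uses a second coordinate. Throughout it, $k\ge1$.

\begin{lemma}\label{sweep}
For $v\in V$ and $j\ge0$ we have $D^j(v)=\beta^{-j}v\beta^j$. If $v_1,\ldots,v_k$ are taken from a fixed finite subset of $V$, then the \emph{sweep}
\[
D^{k-1}(v_k)\cdots D(v_2)\,v_1
\]
has length $O(k)$ in $G$.
\end{lemma}

\pf On the first two coordinates, and for a letter $c$, the map $\beta^{-1}v\beta$ acts by
\[
(cx,y)\mapsto(x,cy)\mapsto(v(x),cy)\mapsto(c\,v(x),y).
\]
So it equals $D(v)$. As $D(v)\in V$, we may iterate. The sweep therefore telescopes to $\beta^{-(k-1)}v_k\beta v_{k-1}\beta\cdots\beta v_1$. \epf

Let $R_{k,e}\in V$ be the block exchange $au\omega\mapsto ua\omega$, where the words $a$ and $u$ have lengths $k$ and $e$. Moving the first letter to position $k+e$ is a sweep of exchanges of adjacent letters, and $R_{k,e}^{-1}$ is the $e$th power of this sweep. Hence $|R_{k,e}|=O(k)$ for each fixed $e$.

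\begin{proposition}\label{diag}
For each fixed $g\in G$ we have $|D^k(g)|=O(k)$.
\end{proposition}

\pf Describe $g$ as in (\ref{table}). Define $\Psi_k\in G$ by
\[
\Psi_k(a\,\iota_j(\omega))=\iota_j(a\omega)\qquad(a\in\F^k),
\]
and define $\Psi'_k$ in the same way from the $\iota'_j$. Let $u_j$ be the prefix which $\iota_j$ puts on the first coordinate. Let $e$ be the greatest length of a word $u_j$, and let $e_j$ be $e$ minus the length of $u_j$. Then
\[
R_{k,e}=\Big(\prod_jR_{k,e_j}[\iota_j]\Big)\Psi_k .
\]
Indeed, on $a\,\iota_j(\Omega)$ the right side changes only the first coordinate, by $au_jwx\mapsto u_jawx\mapsto u_jwax$, where $w$ has length $e_j$. The maps $\iota_j$ do not depend on $k$, so $|\Psi_k|=O(k)$. Likewise $|\Psi'_k|=O(k)$.

For $i\neq1$, let $N_{k,i}$ move the first $k$ letters of coordinate $i$ to the front of coordinate $1$, keeping their order, and let $N_{k,1}$ be the identity. We have
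\[
\Psi'_k\,D^k(g)\,\Psi_k^{-1}=\Big(\prod_jN_{k,\gamma_j(1)}[\iota'_j]\Big)\,g,
\]
since both sides send $\iota_j(a\omega)$ to $\iota'_j(a\,\gamma_j(\omega))$. If $\Gamma$ is trivial we are done. Otherwise $|I|\ge3$, so given $i\ne1$ we can choose $i'\notin\{1,i\}$. The $k$th power of a baker's map transfers $k$ letters and reverses their order, so $N_{k,i}=\beta_{i',1}^k\beta_{i,i'}^k$. This has length $O(k)$, and only finitely many $i$ occur. \epf

We also need copies supported on a single strip, and on a hyperplane of strips.

\begin{lemma}\label{lengths}
The following estimates hold uniformly in $k\ge1$, $q\ge0$ and $u,b\in\F^k$.
\begin{enumerate}
\item $|g[0^q]|=O(q+|g|)$, uniformly in $g\in G$.
\item $|X_u|=O(k)$.
\item For each fixed $g\in G$, the elements
\[
\prod_{a\in\F^k}g[a0^q]\qquad\text{and}\qquad\prod_{a\in\F^k,\ a\cdot b=1}g[a0^q]
\]
have length $O(k+q)$.
\end{enumerate}
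\end{lemma}

\pf For $q\ge1$ we have $g[0^q]=t^{q-1}g[0]t^{-(q-1)}$, which gives the first point. The translation $X_u$ is a sweep in which each $v_i$ is either the identity or the flip of the first letter. This gives the second point.

The first product in the third point is $D^k(g[0^q])$. For $q=0$ Proposition \ref{diag} applies. For $q\ge1$ it is the conjugate of $D^k(g[0])$ by $D^k(t^{q-1})=\beta^{-k}t^{q-1}\beta^k$, so it has length $O(k+q)$. The same reasoning, with $g[10]$ and $t[1]$ in place of $g[0]$ and $t$, shows that $|D^{k-1}(g[10^q])|=O(k+q)$.

The second product is trivial if $b=0$. Otherwise let $i_0$ be the first index with $b_{i_0}=1$. For $1\le i<k$, let $v_i\in V$ be the identity if $i<i_0$, and otherwise put
\[
v_i(c\,c'\omega)=c'\,(c+b_{i+1}c')\,\omega\qquad(c,c'\in\F).
\]
The sweep $Y=D^{k-2}(v_{k-1})\cdots v_1$, which is trivial if $k=1$, carries a running sum to the right. It permutes the prefixes of length $k$, and the image of $a$ has last letter $a\cdot b$. Consequently
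\[
\prod_{a\cdot b=1}g[a0^q]=Y^{-1}D^{k-1}(g[10^q])\,Y ,
\]
and $|Y|=O(k)$ by Lemma \ref{sweep}. \epf

\section{Heisenberg systems and related averages}\label{heis}

\subsection{The Walsh transform}

For a Banach space $B$ and a function $v:\F^k\to B$, put $\widehat v(b)=\E_a(-1)^{a\cdot b}v(a)$. Let $\theta_k(B)$ be the least constant such that
\[
\E_b\|\widehat v(b)\|\le\theta_k(B)\max_a\|v(a)\|\qquad\text{for all }v .
\]
The next lemma is a weak form of Bourgain's theorem \cite{Bourgain}, and we include its short proof.

\begin{lemma}\label{walsh}
Suppose that $B$ has type $p>1$ with constant $T$, and let $k_0$ be a positive integer with $Tk_0^{1/p-1}\le1/2$. Then
\[
\theta_k(B^*)=\theta_k(B)\le2^{1-k/k_0}.
\]
\end{lemma}

\pf Both $\theta_k(B)$ and $\theta_k(B^*)$ equal the supremum of
\[
\big|\E_{a,b}(-1)^{a\cdot b}\langle\varphi(b),v(a)\rangle\big|
\]
over functions $v$ and $\varphi$ with values in the unit balls of $B$ and $B^*$.

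Let $w_k$ be the norm of $v\mapsto\widehat v$ on $L^p(\F^k;B)$, for the uniform probability measure. Then $\theta_k(B)\le w_k\le1$. Transforming one group of variables at a time shows that $w_{k+l}\le w_kw_l$. If $u_1,\ldots,u_k$ is the standard basis of $\F^k$, a change of variables gives
\[
\widehat v(b)=\E_a(-1)^{a\cdot b}\,\frac1k\sum_{i=1}^k(-1)^{b_i}v(a+u_i).
\]
By convexity and the type inequality, $\E_b\|\widehat v(b)\|^p\le T^pk^{1-p}\,\E_a\|v(a)\|^p$. So $w_{k_0}\le1/2$, and hence $w_k\le2^{-\lfloor k/k_0\rfloor}$. \epf

\subsection{Short elements}\label{conv}

Until the end of Section \ref{global}, let $\pi$ be a representation of $G$ on an arbitrary Banach space $B$, satisfying (\ref{growth}) for some $M\ge1$ and $\sigma>0$. We write $\xi x$ for $\pi(\xi)x$ when $\xi\in\R G$, and we identify finitely supported measures with elements of $\R G$. The \emph{displacement} of $x\in B$ is
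\[
\delta(x)=\max_{1\le i\le r}\|s_ix-x\| .
\]
For an integer parameter $k\ge1$ we put
\[
L=2kMe^{\sigma k}\qquad\text{and}\qquad\theta=\theta_k(B).
\]
We write $\alpha\preceq\alpha'$ if $\alpha\le L^C\alpha'$ with an exponent $C$ independent of $k$, $M$, $\sigma$, $B$, $\pi$ and the vectors involved. As $L\ge2$, constant factors are absorbed by this notation.

Our constructions produce elements of $G$ depending on $k$. We call such a family \emph{short} if its lengths are $O(k)$. A \emph{short average} is a convex combination of short elements. A product of boundedly many short averages is a short average. For $g$ short and $\mu$ a short average we have
\begin{equation}\label{basic}
\|\mu x\|\preceq\|x\|,\qquad\|gx-x\|\preceq\delta(x),\qquad\delta(\mu x)\preceq\delta(x).
\end{equation}
The first estimate follows from (\ref{growth}). The second follows by telescoping along a word for $g$, which gives $\|gx-x\|\le|g|Me^{\sigma|g|}\delta(x)$. For the third, write $s_igx-gx=(s_igx-x)-(gx-x)$ and average.

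\subsection{Averaging over a Heisenberg system}

A \emph{Heisenberg system} consists of two homomorphisms $a\mapsto X_a$ and $b\mapsto Z_b$ from $\F^k$ to $G$, and an involution $z$ commuting with both images, such that
\[
Z_bX_a=z^{a\cdot b}X_aZ_b .
\]
It is \emph{short} if all the $X_a$, the $Z_b$ and $z$ are short. We write $\overline X=\E_aX_a$ and $\overline Z=\E_bZ_b$.

Our basic example is built from an involution $s\in G$. We take the translations $X_a$, together with
\begin{equation}\label{example}
Z_b=\prod_{a\cdot b=1}s[a],\qquad z=D^k(s).
\end{equation}
The $s[a]$ are commuting involutions, so $Z$ is a homomorphism. Translation by $a$ preserves the set $\{c: c\cdot b=1\}$ if $a\cdot b=0$, and exchanges it with its complement otherwise. The required relation therefore follows from (\ref{transl}). When $s$ is the flip of the first letter, this system lies in the centralizer $C_V(z)\cong\mathrm{Maps}(\CS,\Z/2)\rtimes V$ described in \cite{Cent}.

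\begin{lemma}\label{gain}
For a short Heisenberg system and $v\in B$,
\[
\|\overline X\,\overline Z(1-z)v\|\preceq\theta\,\delta(v)\qquad\text{and}\qquad\|\overline Z\,\overline X(1-z)v\|\preceq\theta\,\delta(v).
\]
\end{lemma}

\pf The roles of $X$ and $Z$ are symmetric, so we prove the first estimate. Put $w=\overline Z(1-z)v$. Then $Z_bw=w$ and $zw=-w$, and $\|w\|\preceq\delta(v)$ by (\ref{basic}). For every $b$ we have
\[
Z_b\overline Xw=\E_a(-1)^{a\cdot b}X_aw .
\]
Since $Z_b^{-1}$ and $X_a$ are short,
\[
\|\overline Xw\|\preceq\E_b\|Z_b\overline Xw\|\le\theta\max_a\|X_aw\|\preceq\theta\|w\|.
\]
\epf

\section{Almost fixed vectors over the set $0\Omega$}\label{local}

We say that an element is \emph{supported in} a set if it is the identity outside that set.

\begin{proposition}\label{step1}
There are short averages $\nu_k$, independent of $\pi$, such that for every short family of elements $g$ supported in $0\Omega$ and every $x\in B$,
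\[
\|g\nu_kx-\nu_kx\|\preceq\theta\,\delta(x).
\]
\end{proposition}

\pf Put $n=rk$. We split words of length $n$ into $r$ blocks of length $k$, one block for each generator. For $a\in\F^k$ and $1\le i\le r$ put
\[
a^{(i)}=0^{(i-1)k}\,a\,0^{(r-i)k}\in\F^n ,
\]
and define
\[
X^i_a=X_{a^{(i)}},\qquad Z^i_b=\prod_{a\cdot b=1}s_i[a^{(i)}],\qquad z_i=\prod_{a\in\F^k}s_i[a^{(i)}].
\]
As with (\ref{example}), this is a Heisenberg system for each $i$. It is short by Lemma \ref{lengths}: for $Z^i_b$ and $z_i$ we use the third point with $q=(r-i)k$, and then the first point with $q=(i-1)k$. The element
\[
y_i=z_i\,s_i[0^n]=\prod_{a\ne0}s_i[a^{(i)}]
\]
is short as well. Put $Q_i=\frac12(1+y_i)\overline{Z^i}$.

Every group element occurring in $Q_i$ is supported in $\bigcup_{a\ne0}a^{(i)}\Omega$. These $r$ sets are disjoint from each other and from $0^n\Omega$. Hence the $Q_i$ commute with each other and with every $s_j[0^n]$.

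Let $A=\E_{u\in\F^n}X_u$, so that $A=\overline{X^i}A$ for all $i$, and put
\[
x'=Q_1\cdots Q_rAx .
\]
We have $s_i[0^n](1+y_i)=z_iy_i(1+y_i)=z_i(1+y_i)$. It follows that
\[
(1-s_i[0^n])x'=\Big(\prod_{j\ne i}Q_j\Big)\,\frac{1+y_i}2\;\overline{Z^i}\;\overline{X^i}(1-z_i)Ax .
\]
By Lemma \ref{gain} and (\ref{basic}),
\begin{equation}\label{gens}
\|s_i[0^n]x'-x'\|\preceq\theta\,\delta(Ax)\preceq\theta\,\delta(x)\qquad(1\le i\le r).
\end{equation}

Now let $g$ be short. Then $g[0^n]$ is a product of $O(k)$ of the elements $s_i[0^n]$, and all the partial products are short by the first point of Lemma \ref{lengths}. Telescoping (\ref{gens}) gives
\[
\|g[0^n]x'-x'\|\preceq\theta\,\delta(x).
\]
On $0\Omega$ the element $t^n$ agrees with $\omega\mapsto0^n\omega$. So if $g$ is supported in $0\Omega$, then $g[0^n]=t^ngt^{-n}$. We may therefore take $\nu_k=t^{-n}Q_1\cdots Q_rA$. \epf

\section{Almost fixed vectors over the whole cube}\label{global}

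We now average over positions of the hole $1\Omega$.

\begin{proposition}\label{step2}
There are finitely supported probability measures $\mu_k$ on $G$ and a constant $C\ge1$, all independent of $\pi$, $M$ and $\sigma$, such that
\[
\delta(\mu_kx)\le(2kMe^{\sigma k})^C\,\theta_k(B)\,\delta(x)\qquad(x\in B,\ k\ge1).
\]
\end{proposition}

\pf Fix $h_0,h_1\in V$ with $h_c(1\omega)=1c\,\omega$ for $c\in\F$. For $a\in\F^k$ put
\[
e_a=X_a[1]\;t[1]^{k-1}\,h_0 .
\]
These elements are short, and $e_a(1\omega)=1a\omega$. We define $\mu_k=\E_ae_a\nu_k$.

Fix $x\in B$, and put $x_1=\nu_kx$ and $x_2=\mu_kx=\E_ae_ax_1$. Write $v\approx v'$ if $\|v-v'\|\preceq\theta\,\delta(x)$. This relation is preserved by averaging, by applying short averages, and by chaining a bounded number of times. We must show that $s_ix_2\approx x_2$ for each $i$. Proposition \ref{step1}, applied to $h^{-1}h'$, gives the following rule.
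\begin{equation}\label{hole}
\text{If $h$ and $h'$ are short and agree on $1\Omega$, then $hx_1\approx h'x_1$.}
\end{equation}

We first show that $h_0x_2\approx h_1x_2$. Consider the elements which are the identity on $0\Omega$ and satisfy
\begin{align*}
X'_u(1c\,a\omega)&=1c\,(a+u)\omega,\\
Z'_b(1c\,a\omega)&=1(c+a\cdot b)\,a\omega,\\
z'(1c\,a\omega)&=1(c+1)\,a\omega
\end{align*}
for $c\in\F$ and $a\in\F^k$. They are obtained from the system (\ref{example}), with $s$ the flip of the first letter, by conjugating by $R_{k,1}$ and then applying $g\mapsto g[1]$. So they form a short Heisenberg system.

Put $v=h_0e_0x_1$, where $e_0$ corresponds to the zero vector. By (\ref{basic}) we have $\delta(v)\preceq\delta(x)$. On $1\Omega$, the element $Z'_bh_0e_0$ agrees with $h_0e_0$, and $X'_a(z')^ch_0e_0$ agrees with $h_ce_a$. Rule (\ref{hole}) therefore gives $\overline{Z'}v\approx v$ and
\[
h_0x_2-h_1x_2\approx\overline{X'}(1-z')v\approx\overline{X'}\;\overline{Z'}(1-z')v .
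\]
The last vector is $\approx0$ by Lemma \ref{gain}, as required.

Next, call $h,h'\in G$ \emph{adjacent} if $h(1\Omega)$ and $h'(1\Omega)$ are disjoint and do not cover $\Omega$. Let $h,h'$ be an adjacent pair which does not depend on $k$. By Lemma \ref{extend} there is $f\in G$, also independent of $k$, such that $fh_0=h$ and $fh_1=h'$ on $1\Omega$. Since $e_a(1\Omega)\subset1\Omega$, rule (\ref{hole}) and the previous paragraph give
\[
hx_2\approx fh_0x_2\approx fh_1x_2\approx h'x_2 .
\]

Finally, any two elements $h,h'\in G$ are joined by a chain of three adjacencies. To see this, choose disjoint bricks $U\subsetneq h(0\Omega)$ and $U'\subsetneq h'(0\Omega)$ with $U\cup U'\ne\Omega$. By Lemma \ref{extend} there are $g,g'\in G$ with $g(1\Omega)=U$ and $g'(1\Omega)=U'$. Then $h,g,g',h'$ is such a chain.

We fix one chain from the identity to each generator $s_i$. These finitely many chains do not depend on $k$, so $s_ix_2\approx x_2$ for every $i$. \epf

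\noindent{\it Proof of Theorem \ref{main}:}
Take $k_0$ from Lemma \ref{walsh} and $C$ from Proposition \ref{step2}, and put
\[
\sigma=\frac1{2Ck_0}.
\]
Let $M\ge1$. Since $e^{1/2}<2$, we can choose $k$ so large that
\[
(2kM)^C\,e^{k/(2k_0)}\,2^{1-k/k_0}\le\tfrac12 .
\]
Put $\mu=\mu_k$. For every representation $\pi$ as in the theorem we then have $\delta(\mu x)\le\frac12\delta(x)$ for all $x$.

As $\mu$ has finite support, telescoping gives $\|\mu x-x\|\le K_1\delta(x)$, with $K_1$ depending only on $\mu$, $M$ and $\sigma$. Also $\delta(x)\le(1+Me^\sigma)\|x\|$. Hence
\[
\|\pi(\mu)^{j+1}-\pi(\mu)^j\|\le K_1(1+Me^\sigma)2^{-j}.
\]
So $\pi(\mu)^j$ converges in norm to an operator $P$, with error $O(2^{-j})$ uniformly in $\pi$. We have $\delta(Px)=0$ for all $x$, and $P$ fixes every invariant vector. Thus $P$ is a projection onto the invariant vectors.

The dual representation $g\mapsto\pi(g^{-1})^*$ also satisfies (\ref{growth}), and $\theta_k(B^*)=\theta_k(B)$. The same argument therefore applies to it, with the same measure $\mu$. Let $\check\mu$ be the image of $\mu$ under inversion. Taking adjoints, we find that $\pi(\check\mu)^j$ converges at the same rate to an operator $P'$ with $P'\pi(g)=P'$ for all $g$.

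Now $P'P=P'$ because $P$ is a limit of averages of the $\pi(g)$, while $P'P=P$ because $P'$ fixes every invariant vector. So $P=P'$, and $\pi(g)P=P=P\pi(g)$. The symmetric probability measures $m_j=\check\mu^j\mu^j$ satisfy $\|\pi(m_j)-P\|=O(2^{-j})$, uniformly in $\pi$. \epf

\section{Fixed points, embeddings and soficity}\label{cors}

\noindent{\it Proof of Corollary \ref{fixed}:}
Write the action as $x\mapsto\pi(g)x+b(g)$. Since $\pi$ is uniformly bounded, $\|b(g)\|=O(|g|)$. The space $B\oplus\R$ has non-trivial type, and the linear representation
\[
(x,\lambda)\mapsto(\pi(g)x+\lambda b(g),\lambda)
\]
has norms $O(1+|g|)$. So for any $\sigma>0$ it satisfies (\ref{growth}) for some $M$. The vector $P(0,1)$ is invariant, and it has last coordinate $1$ because $P$ is a limit of averages. Its first coordinate is the desired fixed point. The case of Hilbert spaces is equivalent to property (T) by the Delorme--Guichardet theorem \cite{BHV}. \epf

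\noindent{\it Proof of Corollary \ref{embed}:}
Given a finitely generated group $H$, let $\Gamma=H\times\Z$ act on $I=\Gamma$ by translation. Apply Fact \ref{simple} and Theorem \ref{main}. \epf

For the last corollary we quote the following criterion. A group is \emph{LEF} if it is locally embeddable in finite groups.

\begin{fact}[\cite{OAI}]\label{crit}
Let $\Lambda\le H$ be infinite finitely generated groups with property (T). Suppose that $H=\langle\Lambda,t_1,\ldots,t_m\rangle$, where $t_i\Lambda t_i^{-1}\le\Lambda$ for every $i$. Let $J\le H$ be a finitely generated subgroup with $[\Lambda,J]=1$, $\Lambda\cap J=1$ and $t_1Jt_1^{-1}\le\Lambda$. If $H$ is sofic, then $J$ is LEF.
\end{fact}

\noindent{\it Proof of Corollary \ref{sofic}:}
Put $U=00\Omega$, and let $\Lambda=G[00]$. This is the subgroup of all elements supported in $U$, and it is isomorphic to $G$. Both $\Lambda$ and $G$ have property (T) by Corollary \ref{fixed}. Call $\tau\in G$ a \emph{compression} if $\tau(U)\subset U$. Every compression conjugates $\Lambda$ into itself.

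We claim that the compressions generate $G$. Suppose first that $g(U)$ meets $U$. By Lemma \ref{extend} there is $\tau\in G$ with $\tau(U)=U\cap g^{-1}(U)$. Then $\tau$ and $g\tau$ are compressions, so $g$ lies in the group they generate. If instead $g(U)$ misses $U$, let $h$ exchange $000\Omega$ with a brick in $g^{-1}(U)$ and fix everything else. The first case applies to both $h$ and $gh$, which proves the claim.

As $G$ is finitely generated, finitely many compressions generate it, and we include $t_1=t$ among them. Let $J=V[01]$. It commutes with $\Lambda$ and meets it trivially, and $tJt^{-1}\le\Lambda$ because $t(0\Omega)=U$.

A finitely presented LEF group is residually finite \cite{VG}. The group $J\cong V$ is finitely presented, infinite and simple \cite{CFP}, so it is not LEF. By Fact \ref{crit}, $G$ is not sofic. \epf

\end{document}
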